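\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{assump}{Assumption}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ran}{Ran}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\YY}{\mathbb{Y}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\veps}{\varepsilon}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
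\newcommand{\F}{\mathscr{F}}
\newcommand{\G}{\mathscr{G}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}

\title[Frozen Gaussians beyond the Heisenberg time]{Frozen Gaussian approximation beyond the Heisenberg time for hyperbolic quantum dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Most error bounds for semiclassical approximations of chaotic dynamics stop at times logarithmic in the semiclassical parameter $\veps$. For uniformly hyperbolic time dependent Hamiltonians, we show that the frozen Gaussian approximation of order $K$, with its corrections placed in the exponent, has error $\Or(\veps^Kt)$ in operator norm up to $t=\veps^{-K}$. For quantized Anosov maps of the torus in any dimension, it follows that a corrected Gutzwiller trace formula holds past the Heisenberg time, and that periodic orbits determine each individual eigenvalue up to an arbitrary power of $\veps$.
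\end{abstract}

\maketitle

\section{Introduction}

We prove in this paper that classical trajectories describe uniformly hyperbolic quantum dynamics for times as long as any prescribed power of $1/\veps$, where $\veps$ is the semiclassical parameter. In a chaotic system the number of trajectories in a semiclassical formula grows exponentially with time. Estimates that add up their errors in absolute value therefore stop at a multiple of the Ehrenfest time, of order $\log(1/\veps)$. Individual eigenvalues become visible only at the Heisenberg time, which is of order $\veps^{-d}$ for a quantum map with $d$ degrees of freedom.

The computations of Tomsovic and Heller \cite{TH} suggest that semiclassical formulas survive long after the Ehrenfest time. Faure \cite[\S1.1]{Fa1}, working with quantized nonlinear Anosov maps, states the goal of reaching the Heisenberg time, so that these formulas resolve individual levels. The leading order formula is expected to last until $t\sim1/\veps$, and in higher dimension even this falls short of the goal; see \cite[Remark 1.11]{Sc}.

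We reach this goal with the high order frozen Gaussian approximation, in the form analyzed by Lu and Yang \cite{LY}. We expand the logarithm of the amplitude instead of the amplitude. Let $U(t,0)$ be the quantum propagator and $V_K(t)$ the resulting approximation of order $K$. Our results can be summarized as follows.

\begin{theorem*}
If the classical flow is uniformly hyperbolic, then for every $K\ge1$
\[
\norm{U(t,0)-V_K(t)}\lesssim\veps^Kt,\qquad 0\le t\le\veps^{-K}.
\]
For a quantized Anosov map of the $2d$-dimensional torus, the zeros near the unit circle of an explicit periodic orbit zeta function give all the eigenvalues, one by one, with error $\Or(\veps^{K-d})$.
\end{theorem*}

The precise statements are Theorems~\ref{thm:main} and~\ref{thm:trace}.

\subsection*{Related works}

The operator $V_1$ is the Herman--Kluk propagator \cite{HK}. Swart and Rousse \cite{SR} and Robert \cite{Ro} justified it up to a small multiple of $\log(1/\veps)$, and Lu and Yang \cite{LY} treated strictly hyperbolic systems at fixed times. These works rest on an integration by parts in a complex direction of phase space, which is always possible because a certain matrix $Z$ is invertible \cite[Lemmas 5.1 and 5.2]{LY}. Our starting point is that $Z^{-1}$ decays exponentially for a hyperbolic flow. The derivatives created by this integration by parts then stay bounded for all time and obey a contracting system of differential equations.

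For nonlinear Anosov maps of the two-torus, Faure \cite{Fa1} proved the trace formula up to any multiple of the Ehrenfest time. The recent results \cite{Mo,Ta} for flows also concern logarithmic times. Schubert \cite{Sc} reached $t\sim\veps^{-1/2}$ for special Lagrangian states on surfaces of constant negative curvature.

The closest work is that of Faure and Tsujii \cite{FT}, which continues \cite{Fa2}. They extract from the prequantum transfer operator of an Anosov map a finite rank operator that satisfies Gutzwiller's formula \cite{Gu} with exponentially small error. They show that it agrees with the Toeplitz quantization up to an error that vanishes as $\veps\to0$. This is a comparison at leading order, and it corresponds to the case $K=1$ of Theorem~\ref{thm:trace}. To resolve the eigenvalues of a given quantization one needs an error below the level spacing, which we obtain by taking $K$ large.

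Several tools come from elsewhere. Extending the phase space to make the semiclassical weight multiplicative is an idea of Cvitanovi\'c and Vattay \cite{CV}, made rigorous in \cite{FT}. We also follow \cite{FT} in using exterior powers to recover the Gutzwiller weights. Corrections in $\veps$ to periodic orbit formulas were derived formally in \cite{GA,VR}, in the latter through differential equations for Taylor coefficients. The dyadic cone decomposition in Section~\ref{sec:stab} and its use for traces are adapted from Baladi and Tsujii \cite{BT1,BT2}.

\subsection*{Organization of the paper}

Section~\ref{sec:prelim} collects facts about wave packets, and Section~\ref{sec:flow} introduces the dynamics. The approximation and the theorems are stated in Section~\ref{sec:form}. Section~\ref{sec:high} computes the residual of the approximation. Section~\ref{sec:stab} contains the main estimate, which bounds the residual by the approximation itself. The proofs are completed in Section~\ref{sec:proof}.

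\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}

For $z=(q,p)\in\RR^{2d}$ put $w=(q+\I p)/\sqrt2$, $\partial_j=\partial/\partial w_j$ and $\bar\partial_j=\partial/\partial\bar w_j$. Repeated indices in $\{1,\dots,d\}$ are summed. We write
\[
\sigma(z,z')=\tfrac12(p\cdot q'-q\cdot p').
\]
The class $C_b^\infty$ consists of the functions that are bounded with all their derivatives.

Constants $C,c$ may depend on the Hamiltonian and on $K$, but not on $\veps$, on times or on points of phase space. For operators, $\Or(\cdot)$ refers to the norm. In $\Or_*(\cdot)$ the constant may also depend on an upper bound for the length of the time interval and on $C_b^\infty$ seminorms of the symbols involved.

\subsection{Wave packet decomposition}

Let $\mathsf W_z=\exp(\I p\cdot x/\veps-q\cdot\partial_x)$ be the phase space translation. For $\alpha\in\NN^d$ set
\[
\psi_z^\alpha=\mathsf W_z\Bigl(\frac{x-\veps\partial_x}{\sqrt{2\veps}}\Bigr)^{\alpha}\frac{e^{-\abs x^2/2\veps}}{(\pi\veps)^{d/4}},
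\qquad
(\F_\alpha u)(z)=(2\pi\veps)^{-d/2}\langle\psi_z^\alpha,u\rangle .
\]
Thus $\F=\F_0$ is the FBI transform. We treat two cases together.

In the \emph{Euclidean case}, $\Lambda=\{0\}$ and $\mc H=L^2(\RR^d)$. In the \emph{periodic case}, $2\pi\veps N=1$ with $N$ an even integer, and $\Lambda$ is the image of $\ZZ^{2d}$ under a symplectic matrix. Then $\mc H$ is the space of tempered distributions invariant under all $\mathsf W_\ell$, $\ell\in\Lambda$. It has dimension $N^d$ and norm $\norm{\F u}_{L^2(\RR^{2d}/\Lambda)}$. In both cases $\mc X^0$ is the space of functions with
\begin{equation}\label{eq:quasi}
F(z+\ell)=e^{\I\sigma(\ell,z)/\veps}F(z),\qquad\ell\in\Lambda,
\end{equation}
that are square integrable over $\RR^{2d}/\Lambda$. All symbols are $\Lambda$-periodic.

For a vector field $X$ let $\nabla_X=X-\frac\I\veps\sigma(z,X)$. The operators $A_j=-\sqrt\veps\,\nabla_{\partial_j}$ and $A_j^*=\sqrt\veps\,\nabla_{\bar\partial_j}$ satisfy, by direct computation,
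\begin{equation}\label{eq:comm}
\begin{gathered}
{}[A_j,A_k^*]=\delta_{jk},\qquad A_j\F=0,\qquad\F_\alpha=(A^*)^\alpha\F,\\
[A_j,b]=-\sqrt\veps\,\partial_jb,\qquad[A_j^*,b]=\sqrt\veps\,\bar\partial_jb .
\end{gathered}
\end{equation}
We use the standard decomposition into Landau levels; see \cite[Ch.~1]{Fo} and \cite{Fa2}.

\begin{prop}\label{prop:landau}
The maps $\F_\alpha/\sqrt{\alpha!}:\mc H\to\mc X^0$ are isometries, and $\mc X^0$ is the orthogonal sum of their ranges. The adjoints are $\F_\alpha^*F=(2\pi\veps)^{-d/2}\int_{\RR^{2d}}F(z)\psi_z^\alpha\ud z$.
\end{prop}

For $n\in\ZZ$ define $\mc X^n$ by $\norm F_{\mc X^n}^2=\sum_\alpha(1+\abs\alpha)^n\norm{\F_\alpha^*F}^2/\alpha!$. For $n\ge0$ this is equivalent to the Sobolev norm of order $n$ built from $\sqrt\veps\nabla$. Hence multiplication by $b$ has norm at most $C_n\norm b_{C^{\abs n}}$ on $\mc X^n$.

Put $\Op(b)=\F^*b\F$, so that $\norm{\Op(b)}\le\sup\abs b$. Since $\norm{(1-\F\F^*)F}^2\le\sum_j\norm{A_jF}^2$, the relations \eqref{eq:comm} give
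\begin{equation}\label{eq:toep}
\F\Op(b)=b\F+\Or_*(\sqrt\veps),\qquad\Op(b)\F^*=\F^*b+\Or_*(\sqrt\veps).
\end{equation}

\section{Schr\"odinger equation and Hamiltonian flow}\label{sec:flow}

We consider $\I\veps\partial_tu=\widehat H(t)u$, where $\widehat H(t)$ is the Weyl quantization of a real function $H(t,z)$, $t\in\RR$. Denote the propagator by $U(t,s)$, the Hamiltonian flow by $\kappa_{t,s}$, and its Jacobian matrix by $\kappa'_{t,s}$. The following assumptions are in force throughout.

\begin{assump}\label{as:A}
The map $t\mapsto H(t,\cdot)\in C^\infty(\RR^{2d})$ is piecewise continuous, and $\sup_{t,z}\abs{\partial_z^\gamma H}<\infty$ for $\abs\gamma\ge2$. In the periodic case, moreover, $H=H_0+H_1$, where both terms have period one in $t$ and:
\begin{itemize}
\item $H_0(t,\cdot)$ is a quadratic form, whose flow $B_t$ from time $0$ has $B_1\in Sp(2d,\ZZ)$;
\item $H_1(t,\cdot)$ is periodic under the lattice $\Lambda_t=B_t\ZZ^{2d}$.
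\end{itemize}
\end{assump}

\begin{assump}\label{as:B}
There is a splitting $\RR^{2d}=E^u(t,z)\oplus E^s(t,z)$, invariant under the flow, whose projections are bounded and uniformly continuous in $z$, uniformly in $t$. For some $\lambda>0$,
\[
\abs{\kappa'_{t,s}v}\le Ce^{-\lambda\abs{t-s}}\abs v\quad\text{if $v\in E^s$, $t\ge s$, or if $v\in E^u$, $t\le s$.}
\]
\end{assump}

The spaces $E^u$ and $E^s$ are then Lagrangian. It is standard that $U(t,s)$ is unitary on $L^2(\RR^d)$ and preserves Schwartz functions and tempered distributions. In the periodic case the spaces of Section~\ref{sec:prelim} at time $t$ are formed with $\Lambda_t$, which we suppress from the notation. The propagator intertwines the translations by $\Lambda_s$ and $\Lambda_t$, and it is unitary between the corresponding spaces $\mc H$; cf.\ \cite[\S2.2]{Fa1}.

The action $S_{t,s}(z)=\int_s^t(\sigma(z,\dot z)-H)$, taken along the trajectory that starts at $z$, satisfies
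\begin{equation}\label{eq:dS}
\mathrm dS_{t,s}=\sigma(\kappa_{t,s}z,\mathrm d\kappa_{t,s}z)-\sigma(z,\mathrm dz).
\end{equation}
Define the unitary operator $(\mc T_{t,s}F)(\kappa_{t,s}z)=e^{\I S_{t,s}(z)/\veps}F(z)$. It respects \eqref{eq:quasi}, because $S_{t,s}(z+B_s\ell)-S_{t,s}(z)=\sigma(B_t\ell,\kappa_{t,s}z)-\sigma(B_s\ell,z)$ for $\ell\in\ZZ^{2d}$, as one checks by differentiating in $t$. By \eqref{eq:dS},
\begin{equation}\label{eq:cov}
\mc T_{t,s}\nabla_X=\nabla_{\kappa'_{t,s}X}\,\mc T_{t,s}.
\end{equation}
In particular $\mc T_{t,s}=\Or_*(1)$ on each $\mc X^n$.

\begin{defn}[Fourier integral operator]
For a bounded function $b$ set
\[
\mc I^{\alpha,\beta}_{t,s}(b)=\F_\alpha^*\,b\,\mc T_{t,s}\F_\beta,\qquad\mc I_{t,s}=\mc I_{t,s}^{0,0}.
\]
\end{defn}

By Proposition~\ref{prop:landau}, $\norm{\mc I^{\alpha,\beta}_{t,s}(b)}\le\sqrt{\alpha!\beta!}\,\sup\abs b$.

We regard symbols as functions of the \emph{end} point of the trajectory. A dot denotes the derivative in $t$ along trajectories. Define matrices $Z=Z_{t,s}$ and $Y=Y_{t,s}$ by $\kappa'_{t,s}\partial_j=Z_{jk}\partial_k+Y_{jk}\bar\partial_k$. Up to a factor $2$, this $Z$ is the matrix of \cite{LY}.

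\begin{prop}\label{prop:Z}
For all $t,s$, the matrix $Z$ is invertible, $\Gamma=Z^{-1}Y$ is symmetric, and $\abs{Z^{-1}},\abs\Gamma\le1$. Put
\[
D_j=\partial_j+\Gamma_{jk}\bar\partial_k,\qquad M_{jk}=-\I D_j\bar\partial_kH,\qquad b_0=\tfrac12\log\det Z,
\]
with $b_0$ continuous and $b_0=0$ at $t=s$. Then
\begin{equation}\label{eq:evol}
\begin{gathered}
\dot Z=ZM,\qquad\dot b_0=\tfrac12\tr M,\qquad\dot\Gamma_{jk}=\I D_j\partial_kH-M_{jl}\Gamma_{lk},\\
(D_jf)^{\displaystyle\cdot}=D_j\dot f-M_{jk}D_kf .
\end{gathered}
\end{equation}
The transpose of $D_j$ is $D_j^{\mathrm t}=-D_j+2(D_jb_0)$.
\end{prop}

\begin{proof}
Write a complex vector as $v=v_1\cdot\partial+v_2\cdot\bar\partial$, with row vectors $v_1,v_2$. A real symplectic map preserves the Hermitian form $\mathfrak h(v)=\abs{v_1}^2-\abs{v_2}^2$. Thus $\abs{xZ}^2-\abs{xY}^2=\abs x^2$, which gives the invertibility and the bounds. The graph $\{(x,x\Gamma)\}$ is the image of a Lagrangian subspace, so $\Gamma$ is symmetric.

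The field $Z_{jk}D_k$ is the derivative with respect to the initial value of $w_j$, so it commutes with the dot. Applying it to $\dot w=-\I\bar\partial H$ and to the conjugate equation gives \eqref{eq:evol}. Since the flow preserves volume, the divergence of $D_j$ can be computed in the initial variables. There $\partial_kZ_{lm}=\partial_lZ_{km}$, so the divergence is $\partial_k(Z^{-1})_{jk}=-(Z^{-1})_{jl}\partial_l\log\det Z=-2D_jb_0$.
\end{proof}

\section{Formulation and main results}\label{sec:form}

Define differential operators by $\mc D_0=1$ and
\begin{equation}\label{eq:Dalpha}
\mc D_{\alpha+e_j}b=\sum_k\alpha_k\mc D_{\alpha-e_k}(\Gamma_{jk}b)+\sqrt\veps\,\mc D_\alpha(D_j^{\mathrm t}b),
\end{equation}
where, to be definite, $j$ is the first nonzero position of $\alpha+e_j$. Then $\mc D_\alpha=\sum_m\veps^{m/2}\mc D_{\alpha,m}$, with $0\le m\le\abs\alpha$ and $\abs\alpha-m$ even. The operator $\mc D_{\alpha,0}$ is multiplication by a polynomial $h_\alpha(\Gamma)$. Put
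\[
H_{\alpha,l}=\frac{\bar\partial^\alpha(\partial\cdot\bar\partial)^lH}{2^l\,l!\,\alpha!},\qquad
\mc L_kb=-\I\sum_{\substack{\abs\alpha+2l+m=2k+2\\ \abs\alpha+2l\ge2}}\mc D_{\alpha,m}(H_{\alpha,l}b).
\]
In particular $\mc L_0=-\frac\I2(\partial_j\bar\partial_jH+\Gamma_{jk}\bar\partial_j\bar\partial_kH)=\frac12\tr M$.

We define $b_k=b_k(t,s,z)$ by $b_k=0$ at $t=s$ and by the identity of formal power series
\begin{equation}\label{eq:bk}
\dot b=e^{-b}\sum_{k\ge0}\veps^k\mc L_ke^b,\qquad b=\sum_{k\ge0}\veps^kb_k .
\end{equation}
For $k=0$ this agrees with Proposition~\ref{prop:Z}. In general it reads $\dot b_k=f_k$, where $f_k$ is a polynomial in the tensors $D^n\Gamma$ ($n\ge0$), the tensors $D^nb_j$ ($n\ge1$, $j<k$), and the derivatives of $H$ of order at least two. So each $b_k$ is an integral along a classical trajectory and does not depend on $\veps$.

The approximation of order $K$ is
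\begin{equation}\label{eq:VK}
V_K(t)=\mc I_{t,0}(a_t),\qquad a_t=\exp\sum_{k=0}^{K-1}\veps^kb_k(t,0,\cdot).
\end{equation}
Explicitly,
\[
V_K(t)u=(2\pi\veps)^{-d}\int_{\RR^{2d}}a_t(\kappa_{t,0}z)\,e^{\I S_{t,0}(z)/\veps}\langle\psi_z^0,u\rangle\,\psi^0_{\kappa_{t,0}z}\ud z .
\]

\begin{theorem}\label{thm:main}
Under Assumptions~\ref{as:A} and~\ref{as:B}, for each $K\ge1$ there are $C,\veps_0>0$ such that, in both the Euclidean and the periodic case,
\[
\norm{U(t,0)-V_K(t)}\le e^{C\veps^Kt}-1\qquad\text{for all $t\ge0$ and $\veps\le\veps_0$.}
\]
\end{theorem}

Now consider the periodic case. Then $\kappa=\kappa_{1,0}$ induces an Anosov map of $\mathbb T^{2d}=\RR^{2d}/\ZZ^{2d}$, and its quantization $U=U(1,0)$ is a unitary matrix of size $N^d$. We show in Section~\ref{sec:high} that the limits
\begin{equation}\label{eq:phik}
\phi_k(z)=\lim_{s\to-\infty}\bigl(b_k(1,s,\kappa z)-b_k(0,s,z)\bigr)
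\end{equation}
exist and are continuous on $\mathbb T^{2d}$. A periodic point, with $\kappa^nz=z+\ell$ and $\ell\in\ZZ^{2d}$, has action $\mathsf S_n(z)=S_{n,0}(z)-\sigma(\ell,z)$. Summing over the fixed points of $\kappa^n$ on the torus, define
\begin{gather*}
\Sigma_{n,K}=\sum_{z}\frac{e^{\I\mathsf S_n(z)/\veps}}{\abs{\det(1-\kappa_{n,0}'(z))}^{1/2}}
\exp\sum_{j=0}^{n-1}\Bigl(\I\operatorname{Im}\phi_0+\sum_{k=1}^{K-1}\veps^k\phi_k\Bigr)(\kappa^jz),\\
\zeta_K(x)=\exp\Bigl(-\sum_{n\ge1}\frac{x^n}n\Sigma_{n,K}\Bigr).
\end{gather*}
For $K=1$ this is Gutzwiller's sum, in which $\operatorname{Im}\phi_0$ supplies the Maslov phase.

\begin{theorem}\label{thm:trace}
In the periodic case, for each $K\ge1$ there are $C>0$ and $\rho\in(0,1)$ such that, for all large even $N$, there is an operator $\wt U$ on $\mc H$ with
\begin{equation}\label{eq:trace}
\norm{\wt U-U}\le CN^{-K},\qquad\abs{\Sigma_{n,K}-\Tr\wt U^n}\le CN^d\rho^n\quad\text{for all $n\ge1$.}
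\end{equation}
Consequently:
\begin{enumerate}
\item[(i)] $\abs{\Tr U^n-\Sigma_{n,K}}\le CN^d(\rho^n+nN^{-K})$ for $1\le n\le N^K$.
\item[(ii)] $\zeta_K$ extends holomorphically to $\abs x<1/\rho$ and has exactly $N^d$ zeros $x_j$ there, counted with multiplicity. The eigenvalues $u_j$ of $U$ can be ordered so that $\abs{u_j-x_j^{-1}}\le CN^{d-K}$ for every $j$.
\end{enumerate}
\end{theorem}

\begin{remark}
The Heisenberg time is $N^d$ and the mean level spacing is $2\pi N^{-d}$. For $K>2d$, the error in (i) at the Heisenberg time tends to zero, and the error in (ii) is a vanishing fraction of the spacing. Estimate (i) is informative only after a multiple of $\log N$, so it complements \cite{Fa1}.
\end{remark}

\begin{remark}
We will see that $\abs{b_k}\le Ct$. The coefficient of $\veps^k$ in the usual expansion of $e^{-b_0}a_t$ contains $b_1^k/k!$ and may grow like $t^k$. This is why the corrections are kept in the exponent.
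\end{remark}

\begin{example}
Let $B\in Sp(2d,\ZZ)$, and let $\varphi$ be a Hamiltonian diffeomorphism of $\mathbb T^{2d}$ such that $\varphi\circ B$ is Anosov. Generate $B$ by a quadratic Hamiltonian during the first half of each period, and $\varphi$ during the second half. Then both assumptions hold. This includes the maps of \cite{Fa1}, and no smallness, pinching or analyticity is required. An autonomous flow on a compact energy surface has a neutral direction, so it violates Assumption~\ref{as:B} and is not covered.
\end{example}

\section{High order approximation}\label{sec:high}

We start with the integration by parts of \cite[Lemma 5.2]{LY}, written so that it allows excited wave packets at both ends.

\begin{lemma}\label{lem:ibp}
For $b\in C_b^\infty$ and any $t,s$,
\[
\mc I^{\alpha+e_j,\beta}(b)=\sum_k\alpha_k\mc I^{\alpha-e_k,\beta}(\Gamma_{jk}b)+\sum_k\beta_k\mc I^{\alpha,\beta-e_k}\bigl((Z^{-1})_{jk}b\bigr)+\sqrt\veps\,\mc I^{\alpha,\beta}(D_j^{\mathrm t}b).
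\]
In particular $\mc I^{\alpha,0}(b)=\mc I(\mc D_\alpha b)$.
\end{lemma}

\begin{proof}
By \eqref{eq:cov}, $(A_j-\Gamma_{jk}A_k^*)\mc T=(Z^{-1})_{jk}\mc TA_k$. With \eqref{eq:comm} this gives
\[
A_j\,b\,\mc T=A_k^*\,\Gamma_{jk}b\,\mc T+(Z^{-1})_{jk}b\,\mc TA_k+\sqrt\veps\,(D_j^{\mathrm t}b)\mc T .
\]
Multiply by $\F_\alpha^*$ on the left and $\F_\beta$ on the right, and use $A_k\F_\beta=\beta_k\F_{\beta-e_k}$ and its adjoint.
\end{proof}

\begin{prop}\label{prop:res}
The residual of $V_K$ is
\[
(\I\veps\partial_t-\widehat H)V_K(t)=\veps^{K+1}(\F^*r_K+\mc R_t)\,a_t\mc T_{t,0}\F .
\]
Here $r_K$ is a polynomial in $\veps$, in finitely many $D^n\Gamma$ ($n\ge0$) and $D^nb_k$ ($n\ge1$, $k<K$), and in derivatives of $H$ of order at least two. For every $n$, the operator $\mc R_t:\mc X^{-n}\to\mc H$ is bounded uniformly in $t$ and $\veps$.
\end{prop}

\begin{proof}
Differentiating $\mathsf W_z$ along a trajectory shows that $\I\veps\partial_t$ acts on $e^{\I S/\veps}\psi_z^0$ as the quantization of the affine Taylor polynomial of $H$ at $z$. The Weyl quantization of the monomial $z'\mapsto(w'-w)^\beta(\bar w'-\bar w)^\gamma$ maps $\psi_z^0$ to
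\[
\veps^{(\abs\beta+\abs\gamma)/2}\,2^{-\abs\beta}\frac{\gamma!}{(\gamma-\beta)!}\psi_z^{\gamma-\beta}
\]
if $\gamma\ge\beta$, and to zero otherwise. Expanding $H$ to order $2K+1$, we obtain
\[
e^{-\I S/\veps}(\I\veps\partial_t-\widehat H)(e^{\I S/\veps}\psi_z^0)
=-\!\!\sum_{2\le\abs\alpha+2l\le2K+1}\!\!\veps^{l+\abs\alpha/2}H_{\alpha,l}\psi_z^\alpha
+\veps^{K+1}\sum_\alpha c_\alpha\frac{\psi_z^\alpha}{\sqrt{\alpha!}} .
\]
The last sum is the Hermite expansion of the Taylor remainder applied to the Gaussian. In the variable $y=(z'-z)/\sqrt\veps$, this remainder divided by $\veps^{K+1}$ is $\Or(\langle y\rangle^{2K+2})$, with all its derivatives in $y$ and $z$. Its quantization therefore maps the Gaussian to a family that is bounded in the Schwartz space, with all $z$-derivatives. Hence $\norm{c_\alpha}_{C^n}\le C_{n,n'}(1+\abs\alpha)^{-n'}$ for all $n,n'$, and $\mc R_t=\sum_\alpha\F_\alpha^*c_\alpha/\sqrt{\alpha!}$ has the stated bound.

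By Lemma~\ref{lem:ibp}, the other terms of the residual add up to $\mc I_{t,0}$ applied to
\[
\I\veps\dot a_t-\sum_{2\le\abs\alpha+2l\le2K+1}\veps^{l+\abs\alpha/2}\mc D_\alpha(H_{\alpha,l}a_t).
\]
Only integer powers of $\veps$ occur. This expression is $a_t$ times a polynomial of the stated kind, and its coefficients of order at most $K$ vanish by \eqref{eq:bk}.
\end{proof}

With $K=1$ and any initial time, Duhamel's formula gives the known estimate
\begin{equation}\label{eq:HK}
\mc I_{t,s}(e^{b_0})=U(t,s)+\Or_*(\veps),\qquad t\ge s.
\end{equation}
For long times this argument fails, since $\sup\abs{a_t}$ grows exponentially. We first show that the factor $r_K$ is harmless.

\begin{lemma}\label{lem:jet}
There is a finite list $\theta=(\theta^0,\dots,\theta^I)$ of tensors $D^n\Gamma$ and $D^nb_k$, with $\theta^0=\Gamma$ and $n\ge1$ otherwise, which contains those occurring in $r_K,f_0,\dots,f_{K-1}$ and obeys a closed system. It consists of the equation for $\Gamma$ in \eqref{eq:evol} and of
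\begin{equation}\label{eq:jet}
\dot\theta^i=-M^{[i]}\theta^i+P_i(t,z,\theta^0,\dots,\theta^{i-1}),\qquad1\le i\le I .
\end{equation}
Here $M^{[i]}$ is the sum of the actions of $M$ on each index of $\theta^i$. The $P_i$ are polynomials in $\theta$ with coefficients bounded in $C_b^\infty$, uniformly in $t$.
\end{lemma}

\begin{proof}
By \eqref{eq:evol}, the derivative of $D^nf$ along the flow is $D^n\dot f$, minus the action of $M$ on each of the $n$ new indices, plus products of $D^lM$ and $D^{n-l}f$ with $1\le l<n$. The tensor $D^lM$ is a polynomial in $\Gamma,\dots,D^l\Gamma$. The linearization of the equation for $\Gamma$ is $\delta\mapsto-M\delta-\delta M^{\mathrm T}$. So the equation for $D^n\Gamma$ has the required form, with $P_i$ depending on $D^l\Gamma$, $l<n$.

For $D^nb_k$, the term $P_i$ involves finitely many $D^l\Gamma$, finitely many $D^lb_j$ with $j<k$, and $D^lb_k$ with $1\le l<n$. Choose the number of derivatives kept for $b_{K-1}$, then for $b_{K-2}$, and so on down to $b_0$ and $\Gamma$. List the derivatives of $\Gamma$ first, then those of $b_0,b_1,\dots$, each by increasing order.
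\end{proof}

We now regard this system as an equation for an unknown $\theta\in\CC^\nu$ along a given trajectory, with $\theta^0$ in the space of symmetric matrices. Then $M$ and $f_k$ are functions of $(t,z,\theta)$. Let $\theta_{t,s}$ be the solution that vanishes at time $s$. It is the list of tensors of the approximation started at time $s$.

\begin{lemma}\label{lem:contract}
There is $r_0>0$ with the following property. Call $\theta(s)$ admissible if $\abs{\theta(s)-\theta_{s,s'}}_\infty\le2r_0$ for some $s'\le s$. Solutions with admissible data exist for all $t\ge s$, and any two of them satisfy
\begin{equation}\label{eq:contract}
\abs{\theta(t)}\le C,\qquad\abs{\theta(t)-\wt\theta(t)}\le Ce^{-\lambda(t-s)/2}\abs{\theta(s)-\wt\theta(s)} .
\end{equation}
Along such a solution, the propagator $E(t,t')$ of $\dot y=-My$ is $\Or(e^{-\lambda(t-t')})$ for $s\le t'\le t$.
\end{lemma}

\begin{proof}
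Write $v=v^u+v^s$ for the complexified splitting. The form $\mathfrak h$ vanishes on each summand, as these are complexified real Lagrangian spaces. If $v_2=0$, then $\abs v^2=\mathfrak h(v)\le2\abs{v^u}\abs{v^s}$, so $\abs v\le C\abs{v^u}$. By Assumption~\ref{as:B}, the vectors of the graph of $\Gamma_{s,s'}$ therefore satisfy
\begin{equation}\label{eq:graph}
\abs{v^s}\le Ce^{-2\lambda(s-s')}\abs{v^u}.
\end{equation}
If $r_0$ is small, the vectors of the graph of an admissible $\Gamma(s)$ then satisfy $\abs v\le C\abs{v^u}$ and $\mathfrak h(v)\ge-Cr_0\abs v^2$. Their images $v(t)$ under the linearized flow obey
\begin{equation}\label{eq:expand}
\abs{v(t')}\le Ce^{-\lambda(t-t')}\abs{v(t)},\qquad s\le t'\le t .
\end{equation}
Thus $\mathfrak h(v(t))=\mathfrak h(v)\ge-\frac12\abs{v(t)}^2$ for small $r_0$, that is, $\abs{v_2(t)}^2\le3\abs{v_1(t)}^2$. The image subspace is therefore always the graph of a matrix $\Gamma(t)$ of norm at most $\sqrt3$. This matrix solves the equation for $\Gamma$, and $\dot v_1=v_1M$. Hence $v_1(t')=v_1(t)E(t,t')$, and \eqref{eq:expand} bounds $E$.

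The difference $\delta=\Gamma-\wt\Gamma$ solves $\dot\delta=-M\delta-\delta\wt M^{\mathrm T}$, which gives \eqref{eq:contract} for $\theta^0$. For $i\ge1$, the propagator of $-M^{[i]}$ is a positive tensor power of $E$. Duhamel's formula and induction on $i$ show that bounded data give bounded solutions. This applies first to $\theta_{t,s}$, and hence to all admissible data. Finally, $\theta^i-\wt\theta^i$ solves the same linear equation with a source bounded by $C\sum_{j<i}\abs{\theta^j-\wt\theta^j}$. A second induction gives \eqref{eq:contract}.
\end{proof}

We record the consequences. For $t\ge s$ we have $\abs{b_k}\le C(t-s)$ and $\abs{Z_{t,s}^{-1}}\le Ce^{-\lambda(t-s)}$. As $s\to-\infty$, $\theta_{t,s}$ converges uniformly, with error $\Or(e^{-\lambda(t-s)/2})$, to a solution $\theta_{t,-\infty}$. So \eqref{eq:phik} exists, and
\begin{equation}\label{eq:phik2}
\phi_k(z)=\int_0^1f_k\bigl(t,\kappa_{t,0}z,\theta_{t,-\infty}(\kappa_{t,0}z)\bigr)\ud t .
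\end{equation}
By \eqref{eq:graph}, the graph of $\Gamma_{t,-\infty}$ is $E^u\otimes\CC$. The Hamiltonian $-H(-t,z)$ also satisfies our assumptions, so $\Gamma_{s,t}$ converges at the same rate as $t\to+\infty$.

\section{Stability of the approximation}\label{sec:stab}

The goal of this section is to bound the residual by the approximation itself, with no loss in $t$.

\begin{prop}\label{prop:stab}
For small $\veps$ and all $t\ge0$,
\[
\norm{(\I\veps\partial_t-\widehat H)V_K(t)}\le C\veps^{K+1}\sup_{0\le s\le t}\norm{V_K(s)} .
\]
\end{prop}

The products of $a_t$ with the monomials in $\theta$ evolve linearly. In a suitable norm this evolution is a contraction, apart from finitely many Landau levels and monomials. We will show that these remaining components are controlled by the single component $V_K$.

\subsection{A linear evolution}

Fix a large integer $\tau$, and put $T=2\tau$. At time $t$ use the coordinate $\xi\in\CC^\nu$ defined by $\theta=\theta_{t,t-\tau}(z)+r_0\xi$. The function $\theta_{t,t-\tau}$ is bounded in $C_b^\infty$, and the values with $\abs\xi_\infty\le2$ are admissible. Let $\xi_{t,s}$ be the coordinate of $\theta_{t,s}$.

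Let $t-s\ge\tau$ and $\abs\xi_\infty\le2$. Along the trajectory that ends at $z$, solve the system from the value $\xi$ at time $s$. Let $G_{t,s}(z,\xi)$ be the coordinate of the solution at time $t$, and let
\[
g_{t,s}(z,\xi)=\exp\int_s^t\sum_{k<K}\veps^kf_k
\]
along this solution. Both functions are holomorphic in $\xi$, and their $z$-derivatives are $\Or_*(1)$. By Lemma~\ref{lem:contract}, with constants independent of $\tau$,
\begin{equation}\label{eq:G}
\abs{G_{t,s}-\xi_{t,s}}\le Ce^{-\lambda(t-s)/2},\qquad\abs{\xi_{t,s}}\le Ce^{-\lambda\tau/2}.
\end{equation}
We take $\tau$ so large that $\abs G_\infty,\abs{\xi_{t,s}}_\infty\le\frac14$ and $e^{-\lambda\tau}\le\frac12$, and that \eqref{eq:cones} below holds.

Let $g^\sharp_{t,s}$ be the value of $e^{-b_0}g_{t,s}$ at $\veps=0$, viewed as a function of $\xi$ and of the initial point. Then
\begin{equation}\label{eq:gsharp}
g^\sharp_{t,s}=\exp\frac12\int_s^t\tr\bigl(M(\Gamma(t'))-M(\Gamma_{t',s})\bigr)\ud t' .
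\end{equation}
By \eqref{eq:contract} it is bounded, and it converges as $t\to\infty$ with error $\Or(e^{-\lambda(t-s)/2})$.

Define a matrix $\bM_{t,s}(z)$ on $\ell^2=\ell^2(\NN^\nu)$ by the Taylor expansions
\begin{equation}\label{eq:Mdef}
g\,G^\mu=\sum_{\mu'}\bM_{\mu\mu'}\,\xi^{\mu'} .
\end{equation}
Cauchy's estimates give
\begin{equation}\label{eq:Mbound}
\partial_z^\gamma\bM_{\mu\mu'}=\Or_*(2^{-\abs\mu-\abs{\mu'}})\quad\text{for every $\gamma$.}
\end{equation}
The vectors $e(\xi)=(\xi^\mu)_\mu$ with $\abs\xi_\infty<1$ span a dense subspace, and $\bM e(\xi)=g\,e(G)$. Hence the operators $\bM_{t,s}\mc T_{t,s}$, acting on $\ell^2$-valued functions, compose like a propagator.

\subsection{An anisotropic norm}

Take a real $\chi\in C_c^\infty(\RR^{2d})$, supported in the unit ball, with $\int\chi^2=1$. Define a second wave packet transform by
\[
(\G F)(z,\eta)=(2\pi)^{-d}\int_{\RR^{2d}}e^{-\I\eta\cdot v-\I\sigma(z,v)/\sqrt\veps}\chi(v)F(z+\sqrt\veps v)\ud v .
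\]
Let $\mc Y^n$ be the space of functions $\Psi(z,\eta)$ that satisfy \eqref{eq:quasi} in $z$ and for which $\langle\eta\rangle^n\Psi$ is square integrable over $(\RR^{2d}/\Lambda)\times\RR^{2d}$. From now on functions may be $\ell^2$-valued.

By Plancherel's theorem, $\G:\mc X^0\to\mc Y^0$ is an isometry. Adjoints will refer to these unweighted spaces. For constant $X$,
\[
\G\sqrt\veps\,\nabla_X=\I(\eta\cdot X)\G+\G',
\]
where $\G'$ is the same transform with the window $-X\chi-\I\sigma(v,X)\chi$. By iteration and duality, $\G:\mc X^n\to\mc Y^n$ and $\G^*:\mc Y^n\to\mc X^n$ are bounded for all $n\in\ZZ$, uniformly in $\veps$. Put
\[
L_{t,s}=\G\,\bM_{t,s}\mc T_{t,s}\,\G^*\quad(t-s\ge\tau),\qquad L_{s,s}=1 .
\]
Then $L_{t,t'}L_{t',s}=L_{t,s}$ whenever the factors are defined.

Split a covector at $(t,z)$ as $\eta=\eta^++\eta^-$, where $\eta^+$ vanishes on $E^u$ and $\eta^-$ vanishes on $E^s$. The map $\eta'\mapsto\wt\eta=(\kappa'_{t,s})^{-\mathrm T}\eta'$ expands the first part and contracts the second. For $\tau$ large and $t-s\ge\tau$,
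\begin{equation}\label{eq:cones}
\begin{aligned}
\abs{\eta'^-}\le\abs{\eta'^+}&\implies\abs{\wt\eta^+}\ge8\abs{\wt\eta^-}\ \text{ and }\ \abs{\wt\eta}\ge8\abs{\eta'},\\
\abs{\wt\eta^+}\le2\abs{\wt\eta^-}&\implies\abs{\eta'}\ge8\abs{\wt\eta}.
\end{aligned}
\end{equation}
Let $1_0$ be the indicator function of $\abs\eta<2$. For $j\ge1$, divide the shell $2^j\le\abs\eta<2^{j+1}$ into the part where $\abs{\eta^+}\ge\abs{\eta^-}$, with indicator $1_j$, and the rest, with indicator $1_{-j}$. The next lemma says that the dynamics increases $j$, up to rapidly decaying terms.

\begin{lemma}\label{lem:cone}
For small $\veps$, $\tau\le t-s\le2\tau$, $j\le j'$ and every $n$,
\[
\norm{1_j(L_{t,s})_{\mu\mu'}1_{j'}}_{\mc Y^0\to\mc Y^0}\le C_n2^{-\abs\mu-\abs{\mu'}}\omega^{-n},\qquad\omega=2^{\max(\abs j,\abs{j'})}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:Mbound} we may assume that $\omega$ is large. Drop the time indices. The kernel of $L_{\mu\mu'}$ at $(z,\eta;z',\eta')$ is
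\[
(2\pi)^{-2d}\veps^{-d}\int e^{\I(\eta'\cdot v'-\eta\cdot v)}e^{\I\Phi}\chi(v)\chi(v')\bM_{\mu\mu'}(z+\sqrt\veps v)\ud v' .
\]
Here $y=z'+\sqrt\veps v'$, the function $v(v')$ is defined by $z+\sqrt\veps v=\kappa(y)$, and
\[
\Phi=S(y)/\veps+\bigl(\sigma(z',v')-\sigma(z,v)\bigr)/\sqrt\veps .
\]
The kernel vanishes unless $\abs{z-\kappa z'}\le C\sqrt\veps$. By \eqref{eq:dS}, $\mathrm d\Phi=\sigma(v,\mathrm dv)-\sigma(v',\mathrm dv')$. So $v$ and $e^{\I\Phi}$ have bounded $v'$-derivatives of all orders on the support. The remaining phase has gradient $\eta'-\kappa'(y)^{\mathrm T}\eta$ and higher derivatives $\Or(\omega)$.

We claim that this gradient has length at least $c\omega$ on the supports of $1_j$ and $1_{j'}$. Suppose not, with $c$ small. Then $\abs\eta$ and $\abs{\eta'}$ are both comparable to $\omega$, so $j,j'\ne0$. Split $\wt\eta=\kappa'(z')^{-\mathrm T}\eta'$ at the point $\kappa z'$. By uniform continuity, $\abs{\wt\eta^\pm-\eta^\pm}\le\abs\eta/100$ when $c$ and $\veps$ are small. If $j'>0$, the first line of \eqref{eq:cones} gives $\abs{\eta^+}>\abs{\eta^-}$ and $\abs\eta\ge4\abs{\eta'}$, so $j>j'$. If $j'<0$, then $j<0$, and the second line gives $\abs{\eta'}\ge4\abs\eta$, so again $j>j'$. Both cases contradict $j\le j'$.

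Repeated integration by parts now bounds the kernel by $C_n\veps^{-d}2^{-\abs\mu-\abs{\mu'}}\omega^{-n}$. In each of the two sets of variables its support has measure $\Or(\veps^d\omega^{2d})$. Schur's test finishes the proof.
\end{proof}

For an integer $r>0$, let $\YY_t$ be the Hilbert space with the norm
\[
\norm\Psi^2=\sum_{j\in\ZZ}2^{-2rj}\norm{1_j\Psi}_{\mc Y^0}^2,
\]
where the indicators are those of time $t$. Then $\mc Y^r\subset\YY_t\subset\mc Y^{-r}$. Unless stated otherwise, norms of functions of $(z,\eta)$, and of operators on them, now refer to these spaces. For $\tau\le t-s\le2\tau$ write
\begin{equation}\label{eq:NC}
L_{t,s}=\mc N+\mc C,\qquad\mc N=\sum_{j>j'}1_jL_{t,s}1_{j'} .
\end{equation}
The part of $\mc N$ with $j-j'=k$ has norm at most $2^{-rk}\sup\norm\bM$. We fix $r$ so that $\norm{\mc N}\le\frac14$. By Lemma~\ref{lem:cone}, $\mc C:\mc Y^{-n}\to\mc Y^n$ is uniformly bounded for every $n$. In particular $L_{t,s}=\Or_*(1)$ from $\YY_s$ to $\YY_t$ for all $t-s\ge\tau$.

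Define
\[
\pi_{\alpha\mu}\Psi=\F_\alpha^*\G^*\Psi_\mu\in\mc H,\qquad\pi=\pi_{00},\qquad
\mc P=\sum_{\abs\alpha,\abs\mu\le R}\frac{\pi_{\alpha\mu}^*\pi_{\alpha\mu}}{\alpha!}.
\]
For fixed $R$, the operator $\mc P$ is a uniformly bounded projection on $\YY_t$, and $\pi\mc P=\pi$.

\begin{lemma}\label{lem:split}
One can fix $R$ so that, for small $\veps$ and all $s$,
\[
L_{s+T,s}=\mc E+\mc P\mc K\mc P,\qquad\norm{\mc E}\le\tfrac12,\quad\norm{\mc K}\le C .
\]
\end{lemma}

\begin{proof}
Write $L_{s+T,s}=L''L'$ as a product of two steps of length $\tau$. Let $1_>=\sum_{\abs j>J}1_j$. By \eqref{eq:NC} we can fix $J$ so that $L''1_>$ and $1_>L'$ have norm at most $\frac12$. Then $\mc K=L''(1-1_>)L'$ differs from $L_{s+T,s}$ by at most $\frac14$.

Since $1-1_>$ has bounded support in $\eta$, we have $\mc K=\G\mc K'\G^*$, where the entries $\mc K'_{\mu\mu'}:\mc X^{-r-1}\to\mc X^{r+1}$ have norm at most $C2^{-\abs\mu-\abs{\mu'}}$. Removing on both sides the Landau levels and the monomials of degree above $R$ changes $\mc K':\mc X^{-r}\to\mc X^r$ by $\Or(R^{-1/2})$. So $\norm{\mc K-\mc P\mc K\mc P}\le\frac14$ for large $R$.
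\end{proof}

\subsection{The remaining components}

\begin{lemma}\label{lem:factor}
For $t\ge s$ and $b\in C_b^\infty$,
\begin{equation}\label{eq:sharp}
\norm{\mc I^{\alpha,\beta}_{t,s}(b)}\le C_{\alpha\beta}\sup\abs{e^{-b_0}b}+\Or_*(\sqrt\veps).
\end{equation}
Moreover, there are uniformly bounded operators $\mc A_s:\YY_s\to\mc H$ and $\mc B_t:\mc H\to\YY_t$, with $\mc P\mc B_t=\mc B_t$ and $\pi\mc B_t=1$, such that for $t=s+kT$, $k\ge0$,
\begin{equation}\label{eq:factor}
\mc PL_{t,s}\mc P=\mc B_tU(t,s)\mc A_s+\Or(2^{-k})+\Or_*(\sqrt\veps).
\end{equation}
\end{lemma}

\begin{proof}
Modulo $\Or_*(\sqrt\veps)$, Lemma~\ref{lem:ibp} reduces the index $\alpha$ to zero. The adjoint of $\mc I^{0,\beta}_{t,s}(b)$ is $\mc I^{\beta,0}_{s,t}(\bar b\circ\kappa_{t,s})$, so the same lemma then reduces the second index to zero. Since $\abs\Gamma,\abs{Z^{-1}}\le1$, the result is
\begin{gather*}
\mc I^{\alpha,\beta}_{t,s}(b)=\mc I_{t,s}(m_{\alpha\beta}b)+\Or_*(\sqrt\veps),\\
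m_{\alpha\beta}=h_\alpha(\Gamma_{t,s})\cdot\overline{h_\beta(\Gamma_{s,t})}\circ\kappa_{s,t}+\Or(\abs{Z_{t,s}^{-1}}),
\end{gather*}
with $m_{\alpha\beta}\in C_b^\infty$. Next, \eqref{eq:toep} and \eqref{eq:HK} give, for $c^\pm\in C_b^\infty$,
\begin{equation}\label{eq:sandwich}
\mc I_{t,s}\bigl(e^{b_0}\,c^+\cdot c^-\circ\kappa_{s,t}\bigr)=\Op(c^+)U(t,s)\Op(c^-)+\Or_*(\sqrt\veps).
\end{equation}
Taking $c^+=e^{-b_0}m_{\alpha\beta}b$ and $c^-=1$ proves \eqref{eq:sharp}.

For \eqref{eq:factor} we may assume $k\ge1$. We have $\pi_{\alpha\mu}L_{t,s}\pi_{\beta\mu'}^*=\mc I^{\alpha,\beta}_{t,s}(\bM_{\mu\mu'})$, and setting $\veps=0$ in $\bM$ costs $\Or_*(\veps)$. After this, \eqref{eq:G} and \eqref{eq:Mdef} give
\[
e^{-b_0}m_{\alpha\beta}\bM_{\mu\mu'}=c^+_{\alpha\mu}\cdot c^-_{\beta\mu'}\circ\kappa_{s,t}+\Or(2^{-k}),
\]
where $c^+_{\alpha\mu}=h_\alpha(\Gamma_{t,s})\xi_{t,s}^\mu$, and $c^-_{\beta\mu'}$ is $\overline{h_\beta(\Gamma_{s,t})}$ times the coefficient of $\xi^{\mu'}$ in $g^\sharp_{t,s}$. The error term is smooth, so \eqref{eq:sharp} applies to it. With \eqref{eq:sandwich} we get
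\[
\pi_{\alpha\mu}L_{t,s}\pi_{\beta\mu'}^*=\Op(c^+_{\alpha\mu})U(t,s)\Op(c^-_{\beta\mu'})+\Or(2^{-k})+\Or_*(\sqrt\veps).
\]
Now replace $c^+$ by its limit as $s\to-\infty$, and $c^-$ by its limit as $t\to\infty$. By the remarks after Lemma~\ref{lem:contract} and by \eqref{eq:gsharp}, this changes them by $\Or(2^{-k})$ in the supremum norm. The limits need not be smooth, but $\norm{\Op(c)}\le\sup\abs c$ is all we use. With these limits put
\[
\mc B_t=\sum_{\abs\alpha,\abs\mu\le R}\frac{\pi_{\alpha\mu}^*\Op(c^+_{\alpha\mu})}{\alpha!},\qquad
\mc A_s=\sum_{\abs\beta,\abs{\mu'}\le R}\frac{\Op(c^-_{\beta\mu'})\pi_{\beta\mu'}}{\beta!}.
\]
Then \eqref{eq:factor} holds, and $\pi\mc B_t=\Op(c^+_{00})=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stab}]
Let $\Delta_t=\mc P-\mc B_t\pi$, so that $\Delta_t=\Delta_t\mc P$ and $\Delta_t\mc B_t=0$. For $m\ge1$ put $t_i=t-(m-i)T$. Applying Lemma~\ref{lem:split} to each step gives
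\[
L_{t,t_0}=\mc E_m\cdots\mc E_1+\sum_{i=1}^mL_{t,t_i}\mc P\mc K_i\mc P\,\mc E_{i-1}\cdots\mc E_1 .
\]
By \eqref{eq:factor}, $\norm{\Delta_tL_{t,t_i}\mc P}\le C2^{i-m}+C_m\sqrt\veps$. Hence
\begin{equation}\label{eq:defect}
\norm{\Delta_tL_{t,t-mT}}\le Cm2^{-m}+C_m\sqrt\veps ,
\end{equation}
with $C$ independent of $m$.

For $t\ge\tau$ define $\mc J_t:\mc H\to\YY_t$ by
\[
\mc J_tu=\G\bigl(a_t\,e(\xi_{t,0})\,\mc T_{t,0}\F u\bigr).
\]
Then $\pi\mc J_t=V_K(t)$, and $\mc J_t=L_{t,s}\mc J_s$ for $s\ge\tau$ and $t\ge s+\tau$. Also $\mc J_t=\Or_*(1)$, since this holds with values in $\mc Y^r$.

Write $t=s+nT$ with $\tau\le s<3\tau$. Put $x_k=\norm{\mc J_{s+kT}}$ and $v=\sup_{t'\le t}\norm{V_K(t')}$; note that $v\ge\norm{V_K(0)}=1$. Lemma~\ref{lem:split} and the identity $\mc P=\Delta+\mc B\pi$ give, for $k<n$,
\[
x_{k+1}\le\tfrac12x_k+C\norm{\Delta_{s+kT}\mc J_{s+kT}}+Cv .
\]
By \eqref{eq:defect} we can fix $m$, and then $\veps_0$, so that the middle term is at most $\frac14x_{k-m}$ for $k\ge m$. The values $x_0,\dots,x_m$ are bounded. Induction on $k$ gives
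\begin{equation}\label{eq:Jbound}
\norm{\mc J_t}\le Cv .
\end{equation}

The factor $r_K$ in Proposition~\ref{prop:res} is a polynomial $\sum_\mu r_{K,\mu}\xi_{t,0}^\mu$ whose coefficients are uniformly bounded in $C_b^\infty$. So the residual applied to $u$ is
\[
\veps^{K+1}\Bigl(\sum_\mu\F^*r_{K,\mu}\G^*(\mc J_tu)_\mu+\mc R_t\G^*(\mc J_tu)_0\Bigr).
\]
The operator $\G^*$ is bounded from $\YY_t$ to $\mc X^{-r}$, and the other factors are bounded from $\mc X^{-r}$ to $\mc H$. Thus \eqref{eq:Jbound} proves the claim for $t\ge\tau$. For $t\le\tau$ it follows directly from Proposition~\ref{prop:res}.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The function $y(t)=\sup_{s\le t}\norm{U(s,0)-V_K(s)}$ is locally bounded, and $V_K(0)=\F^*\F=1$. By Duhamel's formula, unitarity and Proposition~\ref{prop:stab},
\[
y(t)\le C\veps^K\int_0^t(1+y(s))\ud s .
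\]
Gronwall's inequality gives $1+y(t)\le e^{C\veps^Kt}$.
\end{proof}

We now work in the periodic case. The space $\YY=\YY_n$ is the same for all integers $n$. The operators $L_n=L_{n,0}$, $n\ge\tau$, satisfy $L_nL_{n'}=L_{n+n'}$. The number $\rho<1$ may increase from line to line. Grouping the terms of $(\mc E+\mc P\mc K\mc P)^m$ by the first and last occurrence of $\mc K$ gives
\begin{equation}\label{eq:twosided}
L_{mT}=\mc E^m+\sum_{i+j=m-1}\mc E^i\mc P\mc K\mc P\mc E^j+\sum_{i+j+k=m-2}\mc E^i\mc P\mc K(\mc PL_{kT}\mc P)\mc K\mc P\mc E^j .
\end{equation}

\begin{lemma}\label{lem:band}
For large $N$ there are a uniformly bounded projection $\Pi$ of rank $N^d$, commuting with all $L_n$, and an operator $\wt U$ on $\mc H$, such that for $n\ge\tau$
\[
\norm{L_n(1-\Pi)}\le C\rho^n,\qquad\Tr(L_n\Pi)=\Tr\wt U^n,\qquad\norm{\wt U-U}\le C\veps^K .
\]
\end{lemma}

\begin{proof}
Insert \eqref{eq:factor} in \eqref{eq:twosided}, and keep only the terms of the last sum with $i,j\le m/3$. We get $\norm{L_{mT}-\mc B'\mc A'}\le\delta$, where $\delta=Cm^22^{-m/3}+C_m\sqrt\veps$ and
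\[
\mc B'=\sum_{i\le m/3}\mc E^i\mc P\mc K\mc B_0U^{-iT},\qquad
\mc A'=\sum_{j\le m/3}U^{(m-2-j)T}\mc A_0\mc K\mc P\mc E^j .
\]
These two operators are bounded independently of $m$. Therefore
\[
(\pi\mc B')(\mc A'\mc B')(\mc A'\mc J_T)=\pi L_{2mT}\mc J_T+\Or(\delta)=V_K(2mT+T)+\Or(\delta).
\]
By Theorem~\ref{thm:main}, the right side is within $\frac12$ of a unitary matrix when $m$ is large and then $\veps$ is small. The three factors on the left are bounded square matrices. So each has an inverse that is bounded independently of $m$ and $N$.

Choose $c_1\in(0,1)$, independent of $m$ and $N$, with $c_1\norm{(\mc A'\mc B')^{-1}}\le\frac12$. On the circle $\abs x=c_1$ the resolvent
\[
(x-\mc B'\mc A')^{-1}=x^{-1}\bigl(1+\mc B'(x-\mc A'\mc B')^{-1}\mc A'\bigr)
\]
is uniformly bounded. The spectral projection of $\mc B'\mc A'$ for the exterior of this circle is $\Pi_0=\mc B'(\mc A'\mc B')^{-1}\mc A'$, of rank $N^d$.

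Fix $m$ so that $\delta$ is small for all large $N$. Then the resolvent of $L_{mT}$ is bounded on the same circle, and its exterior spectral projection is $\Pi=\Pi_0+\Or(\delta)$. So $\Pi$ has rank $N^d$, and it commutes with all $L_n$. Cauchy's formula gives $\norm{L_{mT}^k(1-\Pi)}\le Cc_1^k$, which implies the first claim.

Since $\pi\mc B'$ has a bounded inverse, $\norm\Psi\le C\norm{\pi\Psi}$ on $\Ran\Pi_0$, and hence on $\Ran\Pi$. Thus $\pi:\Ran\Pi\to\mc H$ is an isomorphism. On $\Ran\Pi$ each $L_n$ is invertible, and the identity $L_{\tau+1}^n=L_\tau^nL_n$ shows that $L_n=(L_{\tau+1}L_\tau^{-1})^n$ there. Let $\wt U$ be the operator on $\mc H$ that corresponds to $L_{\tau+1}L_\tau^{-1}$ under $\pi$. Then $\pi L_n\Pi=\wt U^n\pi\Pi$, which gives the second claim.

Finally, $V_K(n)=\pi L_{n-T}\mc J_T$ for large $n$, so
\[
\norm{V_K(n+1)-\wt UV_K(n)}\le C(1+\norm{\wt U})\rho^n .
\]
Take $n$ of order $\log N$ with $\rho^n\le\veps^K$. By Theorem~\ref{thm:main}, $\norm{V_K(n)^{-1}}\le2$. Proposition~\ref{prop:stab} and Duhamel's formula on $[n,n+1]$ give $V_K(n+1)-UV_K(n)=\Or(\veps^K)$. Hence $\norm{\wt U-U}\le C\veps^K(1+\norm{\wt U})$, and the third claim follows.
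\end{proof}

To obtain the Gutzwiller weights we need some auxiliary operators. With $E$ as in Lemma~\ref{lem:contract}, set
\[
\Theta_{t,s}(z,\xi)=\partial_\xi G_{t,s}\oplus E(t,s).
\]
This matrix is holomorphic in $\xi$ and multiplicative along solutions, and it has norm $\Or(e^{-\lambda(t-s)/2})$. For $0\le l\le\nu+d$, define $\bM^{(l)}$ and $L^{(l)}$ by replacing $g$ in \eqref{eq:Mdef} with $g\wedge^l\Theta$. They act on functions with values in $\ell^2\otimes\wedge^l\CC^{\nu+d}$, and $L^{(0)}=L$.

Lemmas~\ref{lem:cone} and~\ref{lem:split} and the decomposition \eqref{eq:NC} use only \eqref{eq:Mbound} and the composition law. So they hold for each $L^{(l)}$, with suitable $r$ and $R$. For $l\ge1$, \eqref{eq:sharp} and \eqref{eq:gsharp} give $\mc PL^{(l)}_{kT}\mc P=\Or(2^{-k})+\Or_*(\sqrt\veps)$. Then \eqref{eq:twosided} gives $\norm{L^{(l)}_{mT}}\le Cm^22^{-m}+C_m\sqrt\veps$. This is less than $\frac12$ for a fixed large $m$ and small $\veps$, so
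\begin{equation}\label{eq:twist}
\norm{L_n^{(l)}}\le C\rho^n,\qquad l\ge1 .
\end{equation}

\begin{lemma}\label{lem:flat}
For $n\ge\tau$, the sum over the fixed points of $\kappa^n$ on the torus
\[
\mathsf t_n^{(l)}=\sum_z\frac{e^{\I\mathsf S_n(z)/\veps}\tr\bM^{(l)}_{n,0}(z)}{\abs{\det(1-\kappa'_{n,0}(z))}}
\]
equals $\Tr\wt U^n+\Or(N^d\rho^n)$ if $l=0$, and is $\Or(N^d\rho^n)$ if $l\ge1$.
\end{lemma}

\begin{proof}
We drop the index $l$, and put $\Pi=0$ when $l\ge1$.

First, the operator $\mc C$ in \eqref{eq:NC} has trace norm $\Or(N^d)$. To see this, consider a block $1_jL_{\mu\mu'}1_{j'}$ with $j\le j'$, and let $s_i$ be its singular values on $\mc Y^0$. The map $\G^*1_{j'}:\mc Y^0\to\mc X^{4d}$ has norm $\Or(\omega^{4d})$. The embedding $\mc X^{4d}\to\mc X^0$ has the singular values $(1+\abs\alpha)^{-2d}$, $\alpha\in\NN^d$, each repeated $N^d$ times. Hence
\[
\sum_is_i^{3/4}\le CN^d\bigl(2^{-\abs\mu-\abs{\mu'}}\omega^{4d}\bigr)^{3/4}.
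\]
Lemma~\ref{lem:cone} bounds $\max_is_i^{1/4}$. Together these give $\sum_is_i\le C_{n'}N^d2^{-\abs\mu-\abs{\mu'}}\omega^{-n'}$ for every $n'$. The weights of $\YY$ cost at most $\omega^{2r}$, so we can sum over all blocks.

Write $n=n_1+(k-1)\tau$ with $\tau\le n_1<2\tau$, and apply \eqref{eq:NC} to each of the $k$ steps. The operator
\[
Q=L_n-\mc N_k\cdots\mc N_1=\sum_{i=1}^kL_{(k-i)\tau}\,\mc C_i\,\mc N_{i-1}\cdots\mc N_1
\]
is of trace class. The first expression gives $\Tr(\Pi Q)=\Tr(\Pi L_n)+\Or(N^d4^{-k})$. The second, with Lemma~\ref{lem:band} or \eqref{eq:twist}, shows that $(1-\Pi)Q$ has trace norm $\Or(N^d\rho^n)$. It remains to show that $\Tr Q=\mathsf t_n$.

Keep $N$ and $n$ fixed. Let $\chi_h=\chi_1(h\eta)$, where $\chi_1\in C_c^\infty$ is real and $\chi_1(0)=1$. The diagonal blocks of $\mc N_k\cdots\mc N_1$ vanish. On functions supported where $\chi_h\neq0$, the norms of $\YY$ and $\mc Y^0$ are equivalent. Therefore
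\[
\Tr Q=\lim_{h\to0}\Tr(\chi_hL_n\chi_h)=\lim_{h\to0}\Tr_{\mc X^0}\bigl((\tr\bM_{n,0})\,\mc T_{n,0}\,\G^*\chi_h^2\G\bigr).
\]
By the definition of $\G$, the kernel of $\G^*\chi_h^2\G$ on $\RR^{2d}$ is $\delta_h(y-y')k_0(y,y')$. Here $\delta_h$ is an approximate identity, and $k_0$ is smooth, vanishes for $\abs{y-y'}>2\sqrt\veps$, and equals $1$ on the diagonal. Using \eqref{eq:quasi}, the last trace is
\[
\sum_{\ell\in\ZZ^{2d}}\int_{[0,1)^{2d}}\tr\bM_{n,0}(\kappa^ny)\,e^{\I(S_{n,0}(y)-\sigma(\ell,\kappa^ny))/\veps}\,\delta_h(y+\ell-\kappa^ny)\,k_0(y,\kappa^ny-\ell)\ud y .
\]
The fixed points of $\kappa^n$ on the torus are nondegenerate, so this tends to $\mathsf t_n$.
\end{proof}

We also use the holomorphic fixed point formula \cite{Ru}. If $g$ and $G$ are holomorphic near the closed unit polydisc, and $G$ maps it into its interior, then $G$ has a unique fixed point $\xi_*$ there. Moreover, the matrix defined by \eqref{eq:Mdef} has trace $g(\xi_*)/\det(1-\partial_\xi G(\xi_*))$.

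\begin{proof}[Proof of Theorem~\ref{thm:trace}]
Let $n\ge\tau$, and let $z$ be a fixed point of $\kappa^n$ on the torus. By periodicity, the fixed point $\xi_*$ of $G_{n,0}(z,\cdot)$ is the coordinate of $\theta_{0,-\infty}(z)$. Write $E=E(n,0)$ for the propagator along this solution. Since $\sum_l(-1)^l\tr\wedge^l\Theta=\det(1-\Theta)$, the fixed point formula gives
\[
\sum_l(-1)^l\tr\bM^{(l)}_{n,0}(z)=g_{n,0}(z,\xi_*)\det(1-E).
\]
By \eqref{eq:phik2} and Liouville's formula,
\[
g_{n,0}(z,\xi_*)=\exp\sum_{j<n}\sum_{k<K}\veps^k\phi_k(\kappa^jz),\qquad
\exp\sum_{j<n}\operatorname{Re}\phi_0(\kappa^jz)=\abs{\det E}^{-1/2}.
\]
The graph of $\Gamma_{0,-\infty}$ is $E^u\otimes\CC$, so $E$ represents the inverse of $\kappa'_{n,0}(z)$ on $E^u$. This is a real map with spectrum inside the unit disc, hence $\det(1-E)>0$. By symplecticity, the eigenvalues of $\kappa'_{n,0}(z)$ are those of $E$ and their reciprocals. Thus
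\[
\abs{\det(1-\kappa'_{n,0}(z))}^{1/2}=\abs{\det E}^{-1/2}\det(1-E).
\]
These identities give $\Sigma_{n,K}=\sum_l(-1)^l\mathsf t_n^{(l)}$. Now Lemmas~\ref{lem:band} and~\ref{lem:flat} prove \eqref{eq:trace} for $n\ge\tau$. For $n<\tau$, both $\Sigma_{n,K}$ and $\Tr\wt U^n$ are $\Or(N^d)$, so \eqref{eq:trace} holds as well.

Statement (i) follows from $\norm{\wt U^n-U^n}\le(1+CN^{-K})^n-1$.

For (ii), \eqref{eq:trace} shows that $\zeta_K(x)=\det(1-x\wt U)e^{f(x)}$ with $f$ holomorphic in $\abs x<1/\rho$. Since $U$ is unitary, the spectrum of $U+h(\wt U-U)$, $0\le h\le1$, stays in the union of the closed discs of radius $CN^{-K}$ about the eigenvalues of $U$. For large $N$ this union lies outside the disc of radius $\rho$, so $\zeta_K$ has exactly $N^d$ zeros. By continuity in $h$, each connected component of the union contains equally many eigenvalues of $U$ and of $\wt U$. A component has diameter at most $2CN^{d-K}$, which gives the required ordering.
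\end{proof}

\end{document}
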